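# A Deterministic Approximation Scheme for Multi-Budgeted Perfect Matching

Claude

*Autonomous unpublished manuscript*

## Abstract

We study perfect matchings in general graphs subject to a constant number $k$ of budget constraints. Deciding feasibility is NP-complete for $k\ge 2$, so one asks for a perfect matching that exceeds each budget by a factor of at most $1+\varepsilon$. Papadimitriou and Yannakakis obtained such a scheme in 2000 through the randomized algorithm for EXACT MATCHING, whose polynomial-time derandomization is still open. The known deterministic schemes for budgeted matchings discard edges, and so do not return perfect matchings.

We give a deterministic polynomial-time scheme for every fixed $k$ and $\varepsilon$. It yields:

1. deterministic $(1+\varepsilon)$-approximate Pareto curves for minimum-weight perfect matching with $k$ objectives, and a PTAS for min-max perfect matching with $k$ scenarios;
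2. a deterministic algorithm for EXACT MATCHING in general graphs that returns a perfect matching and misses the prescribed number of red edges by at most $\varepsilon n$.

The main ingredient is a structural property of Edmonds' weighted search. If a matching cannot be augmented cheaply, then every light perfect matching has its weight divided by a partition that it crosses only a constant number of times. This partition belongs to a list computable in polynomial time.

## 1 Introduction

Let $G=(V,E)$ be a graph on $n$ vertices, with a weight function $w:E\to\mathbb Q_+$, length functions $\ell_1,\dots,\ell_k:E\to\mathbb Q_+$ and budgets $L_1,\dots,L_k\in\mathbb Q_+$. The minimization version of $k$-BUDGETED PERFECT MATCHING is

$$\text{minimize } w(M)\quad\text{subject to } M \text{ is a perfect matching},\ \ \ell_i(M)\le L_i\ \ (1\le i\le k).$$

Grandoni and Zenklusen [13] observed that feasibility is NP-complete already for $k=2$. The appropriate goal is therefore a *multi-criteria PTAS*: a polynomial-time algorithm that returns a perfect matching of weight at most $1+\varepsilon$ times the optimum and $i$th length at most $(1+\varepsilon)L_i$.

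Two methods address this kind of problem. The algebraic method [20] rounds the lengths and calls an algorithm for EXACT MATCHING, which asks for a perfect matching with a prescribed number of red edges [19]. In general graphs the only known polynomial-time algorithms for that problem are randomized [18].

The patching method [3, 12, 13] rounds a fractional solution and is deterministic, but it leaves a few vertices exposed. This is harmless when any matching is allowed. For perfect matchings it is the whole difficulty, since the last augmenting path may be as long as the budgets themselves. For example, take an even cycle whose two perfect matchings have length vectors $(2,0)$ and $(0,2)$. The budgets $(1,1)$ are fractionally feasible, but each perfect matching violates one of them by a factor of two.

We show how to deal with the exposed vertices.

### 1.1 Our Results

All our algorithms are deterministic. Running times omit a factor polynomial in the encoding length of the input. Our main result, proved in Section 4, is the following.

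**Theorem 1.** *Given $G$, lengths $\ell_1,\dots,\ell_k$, budgets $L_1,\dots,L_k$ and $\varepsilon\in(0,1]$, one can in time $n^{O(k^6/\varepsilon^2)}$ either find a perfect matching $M$ with $\ell_i(M)\le(1+\varepsilon)L_i$ for all $i$, or correctly report that no perfect matching satisfies all the budgets.*

The objective can be treated as one more length. The short proofs of the next two corollaries are in the appendix.

**Corollary 2.** *For fixed $k$ and $\varepsilon$, one can compute in polynomial time a set of perfect matchings that contains, for every perfect matching $X$, some $M$ with $\ell_i(M)\le(1+\varepsilon)\ell_i(X)$ for all $i$. Hence there is a multi-criteria PTAS for the minimization version of $k$-BUDGETED PERFECT MATCHING, and a PTAS for minimizing $\max_i\ell_i(M)$ over perfect matchings.*

Lower bounds and signed weights can be handled with an additive error. For $w:E\to\mathbb Q$, let $\nu(w)$ be the maximum of $\sum_{e\in M}|w(e)|$ over all matchings $M$.

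**Corollary 3.** *Fix $k$ and $\varepsilon$. Given $w_1,\dots,w_k:E\to\mathbb Q$ and intervals $I_1,\dots,I_k$, one can in polynomial time either find a perfect matching $M$ such that each $w_i(M)$ is within $\varepsilon\nu(w_i)$ of $I_i$, or correctly report that no perfect matching has $w_i(M)\in I_i$ for all $i$.*

*In particular, if some perfect matching has exactly $r$ red edges, one can find a perfect matching whose number of red edges is within $\varepsilon\nu$ of $r$. Here $\nu\le n/2$ is the largest size of a red matching.*

There are barriers to the obvious strengthenings of Theorem 1. The factor $1+\varepsilon$ cannot be removed unless P = NP [13]. A running time polynomial in $1/\varepsilon$ would put EXACT MATCHING in P, using one budget for red edges and one for blue edges. If $k$ is part of the input, no constant factor is achievable in polynomial time unless NP has quasi-polynomial algorithms [15].

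The proof rests on the following result (see Section 3). For an edge set $X$ and a vertex set $W$, we write $X[W]$ for the edges of $X$ with both ends in $W$.

**Theorem 4. (Augment or split)** *Let $H$ be a graph on $n$ vertices, $Z$ a matching of $H$ that is not perfect, $c:E(H)\to\mathbb Q_+$ a cost function that vanishes on $Z$, and $0<\gamma\le K$. Suppose that every matching with $|Z|+1$ edges costs more than $25\gamma$. Then one can compute, in time $n^{O(K/\gamma)}$, a list of partitions of $V(H)$ with the following property.*

*For every perfect matching $X$ with $c(X)\le K$ and $c(e)\le\gamma$ for all $e\in X$, the list contains a partition $\mathcal W$ such that*

*(a) at most $4K/\gamma$ edges of $X$ join different classes of $\mathcal W$;*

*(b) $c(X\setminus X[W])\ge\gamma$ for every class $W\in\mathcal W$.*

The algorithm first uses patching to find a matching that respects the budgets and exposes $O(k^2)$ vertices. It then tries to augment this matching, paying only for the edges that it adds. If all augmentations are cheap, it is done.

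Otherwise it applies Theorem 4 to an unknown feasible solution $X$. By (a), it can guess the edges of $X$ between classes and delete all other edges between classes. By (b), this divides the length of $X$ among independent parts in a nontrivial way. The total length of $X$ is bounded, so this can happen only a constant number of times.

It is essential that removing an edge of $Z$ is free. An expensive augmentation then gives information about the lengths in $X$, however unrelated $Z$ and $X$ may be.

### 1.2 Related Work

For matchings that need not be perfect, Berger, Bonifaci, Grandoni and Schäfer [3] gave a PTAS for one budget, later improved to an efficient PTAS [5]. Grandoni and Zenklusen [13] handled two budgets. Any constant number of budgets is treated by Chekuri, Vondrák and Zenklusen [4] and by Grandoni, Ravi, Singh and Zenklusen [12]. Our Section 2 is the patching argument of [12, 13], restated in the form we need. Almost perfect matchings under color constraints were studied by Yuster [23] and by Aprile and Di Summa [2].

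For perfect matchings, the scheme of Papadimitriou and Yannakakis [20] is randomized and polynomial in $1/\varepsilon$. Deterministic schemes are known where the exact problem can be solved deterministically, for example in planar graphs [1].

In bipartite graphs with a perfect matching having $r$ red edges, El Maalouly [9] finds one with between $r/2$ and $3r/2$ red edges. Dürr, El Maalouly and Wulf [7] find one with between $r/3$ and $r$. These guarantees are relative to $r$, so they are incomparable with Corollary 3.

A recent preprint of Du [6] claims a polynomial-time algorithm for bipartite EXACT MATCHING, which would subsume our algorithmic results in the bipartite case. For general graphs, Goel [11] derives a deterministic running time of $2^{n^{o(1)}}$ from recently announced lower bounds for the permanent. We are not aware of an earlier deterministic polynomial-time multi-criteria scheme for perfect matchings in general graphs.

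Our strategy of either rounding or finding a thin place on which to branch is in the spirit of Lenstra's algorithm [16]. The idea that the absence of small improvements makes guessing useful appears in [7]. We choose cuts by averaging over thresholds, as in region growing [10]. The additional work is in handling blossoms, and in showing that the cut divides the cost of the unknown solution.

## 2 Almost Perfect Matchings

We use a theorem of Stromquist and Woodall [22] in the following form. Given $q$ finite non-atomic measures on an interval and $\alpha\in[0,1]$, some union of at most $q$ subintervals carries exactly an $\alpha$ fraction of each measure.

**Lemma 5.** *Suppose that the perfect matching polytope of an $n$-vertex graph contains a point $x$ with $\ell_i^Tx\le L_i$ for $1\le i\le k$. Then one can find in time $n^{O(k)}$ a matching $Z$ with $|Z|\ge n/2-16k^2$ and $\ell_i(Z)\le L_i$ for all $i$.*

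*Proof.* We first show how to patch a matching $Z$ with a perfect matching $M$, given $\alpha\in[0,1]$. List the edges $e_1,\dots,e_N$ of $Z\triangle M$ component by component, following each path or cycle in order. Assign to $e_j$ the cell $[j-1,j]$.

For each $i$, define two measures on $[0,N]$. The first has density $\ell_i(e_j)$ on the cells of edges $e_j\in Z$, and the second has this density on the cells of edges $e_j\in M$. Both vanish elsewhere. Let $J$ be a union of at most $2k$ intervals that carries an $\alpha$ fraction of all $2k$ measures. We find $J$ by trying all cells for its endpoints and solving a linear program.

Mark every edge whose cell contains an endpoint of one of the intervals. In each cycle with a marked edge, also mark the first edge. At most $16k$ edges are marked. Let $Z'$ consist of $Z\cap M$, the unmarked edges of $M\setminus Z$ whose cells lie in $J$, and the unmarked edges of $Z\setminus M$ whose cells lie outside $J$.

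If two unmarked edges of $Z\triangle M$ share a vertex, their cells are both inside or both outside $J$, so exactly one of them is in $Z'$. Hence $Z'$ is a matching, and each vertex that it exposes is exposed by $Z$ or is an end of a marked edge. Therefore

$$|Z'|\ge|Z|-16k,\qquad \ell_i(Z')\le(1-\alpha)\ell_i(Z)+\alpha\,\ell_i(M)\quad\text{for all } i.$$

Now compute a vertex of the perfect matching polytope intersected with the budget constraints. It lies on a face of dimension at most $k$. So it can be written in polynomial time as a convex combination of perfect matchings $M_0,\dots,M_q$, with $q\le k$ and positive coefficients $\lambda_0,\dots,\lambda_q$ [14]. Start from $M_0$ and patch successively with $M_j$, using $\alpha=\lambda_j/(\lambda_0+\dots+\lambda_j)$. $\square$

## 3 A Property of Expensive Augmentations

In this section we prove Theorem 4. Let $H,Z,c,\gamma,K$ be as in its statement, and fix a vertex $a$ exposed by $Z$. We recall Edmonds' search (Section 3.1), compare its dual solution with an arbitrary perfect matching (Section 3.2), and construct the partitions (Section 3.3).

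### 3.1 The Weighted Search

We run one search of Edmonds' weighted matching algorithm [8] from the single root $a$, starting with all dual variables equal to zero. This is a valid start because $c\ge0$ and $c$ vanishes on $Z$. There are no initial blossoms, so no blossom is ever expanded.

At each time $t\ge0$ the vertices are partitioned into *nodes*. Each node is *outer*, *inner* or *unreached*. Inner and unreached nodes are single vertices, and the outer and inner nodes form an alternating tree. Initially $\{a\}$ is outer and all other vertices are unreached.

The potential $p_t(v)$ of a vertex starts at zero. It grows at rate $1$ while $v$ lies in an outer node, and falls at rate $1$ while $v$ is inner. For a vertex set $S$, let $y_t(S)$ be the total time in $[0,t]$ during which $S$ was an outer node. The *slack* of an edge $e=uv$ is

$$s_t(e)=c(e)-p_t(u)-p_t(v)+2\sum_{S\supseteq\{u,v\}}y_t(S).\tag{1}$$

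Whenever an edge of slack zero joins an outer node to another node that is not inner, one of three operations is performed.

- If the other node is an unreached vertex covered by $Z$, it becomes inner and its mate becomes outer.
- If the other node is outer, the nodes on the resulting cycle of the tree are merged into one outer node.
- If the other node is an exposed vertex, the search stops.

There are $O(n)$ operations. The state at time $t$ means the state after all operations at that time. Until the search stops, it has the following standard invariants (see [17, 21]).

**(E1)** All slacks are nonnegative, and the edges of $Z$ have slack zero.

**(E2)** Every set $S$ that has been an outer node is contained in a current outer node. Exactly one vertex of $S$, its *base*, is not matched by $Z$ inside $S$. The base has never been inner, and no vertex of $S$ was reached before it.

**(E3)** An edge of $Z$ between different nodes joins either two unreached vertices, or an inner vertex and the base of an outer node. In the second case its ends were reached at the same time. All exposed vertices other than $a$ are unreached.

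**(E4)** For each vertex $v$ of an outer node $B$, there is an even $Z$-alternating path from $a$ to $v$ of cost $t-p_t(v)$. It consists of the *stem* of $B$, which runs from $a$ to the base and meets $B$ only there, followed by a path inside $B$.

The cost in (E4) follows from (1): the path has zero slack, and switching along it preserves the number of matching edges inside every set $S$ with $y_t(S)>0$.

If the search stops at time $t$, then (E4) gives an augmenting path of cost $t$. Our hypothesis therefore implies that it is still running at time $25\gamma$. Below we only consider times $t\le8\gamma$.

For an outer node $N$, let $P_t(N)$ be the potential of its base. For any other node, let $P_t(N)$ be the potential of its only vertex. By (E2), $|P_t(N)|$ is the time elapsed since the first vertex of $N$ was reached, or zero if $N$ is unreached. We drop the subscript $t$ when it is clear.

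### 3.2 Comparison with a Perfect Matching

Let $X$ be a perfect matching of $H$, and let $d(S)$ be the number of edges of $X$ leaving $S$. Every node has odd size, so $d(N)$ is odd. Call a node $N$ *regular* if $d(N)=1$, and *irregular* otherwise. Only outer nodes can be irregular.

**Lemma 6.** *At every time $t$,*

$$c(X)=t+s(X)+\sum_S y(S)\bigl(d(S)-1\bigr).\tag{2}$$

*If $N$ is a regular node and the edge of $X$ leaving $N$ has its end in $N$ at $v$, then*

$$p(v)=P(N)-c(X[N])+s(X[N])+\sum_{S\subseteq N}y(S)\bigl(d(S)-1\bigr).\tag{3}$$

*Proof.* If $y(S)>0$, then $2|X[S]|=|S|-d(S)$ and $2|Z[S]|=|S|-1$. Summing (1) over $X$ and over $Z$ gives

$$c(X)-s(X)=\sum_u p(u)-\sum_S y(S)\bigl(|S|-d(S)\bigr),$$

$$0=\sum_u p(u)-p(a)-\sum_S y(S)\bigl(|S|-1\bigr).$$

Since $p(a)=t$, subtraction yields (2).

Equation (3) is trivial if $N$ is a single vertex. Otherwise sum (1) over $X[N]$ and over $Z[N]$, and subtract in the same way. The first matching covers all of $N$ except $v$, and the second covers all of $N$ except its base. $\square$

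The next lemma shows that an outer node cannot contain almost all the cost of $X$.

**Lemma 7.** *Every outer node $B$ at a time $t\le8\gamma$ satisfies $c(X\setminus X[B])>\gamma$.*

*Proof.* Take the graph on $V(H)$ formed by $X$, $Z$ and the stem of $B$. Contract $B$ to one vertex $\beta$, delete loops, and call the result $H'$. The set $Z'=Z\setminus Z[B]$ is a matching of $H'$ that is not perfect. We claim that it is not maximum.

Suppose it is. Let $D$ be the set of vertices missed by some maximum matching of $H'$, and let $A$ be the set of their neighbors outside $D$. By the Gallai–Edmonds theorem [17], $H'[D]$ has more than $|A|$ components, all of odd size.

Switching along the stem shows that $\beta\in D$. Hence every vertex of $A$ meets exactly one edge of $X$. On the other hand, every vertex of $H'$ meets an odd number of edges of $X$. So each component of $H'[D]$ is left by an edge of $X$, which must end in $A$. This is a contradiction.

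Thus $H'$ has a matching with $|Z'|+1$ edges. The stem costs at most $t$, so this matching costs at most $c(X\setminus X[B])+t$. In $H$ it covers at most one vertex of $B$. Let $v$ be that vertex, or the base if there is none.

By (E4), $B\setminus\{v\}$ has a perfect matching of cost at most $t-p(v)\le2t$. Adding it gives a matching of $H$ with $|Z|+1$ edges. Therefore $c(X\setminus X[B])+3t>25\gamma$, and the lemma follows. $\square$

Now consider the component of $X\triangle Z$ containing $a$. It is a path

$$Q=v_0\,v_0'\,v_1\,v_1'\cdots v_m\,v_m',$$

where $v_0=a$, $v_jv_j'\in X$, $v_j'v_{j+1}\in Z$, and $v_m'$ is exposed by $Z$. Call $v_j$ an *exit* if $v_j$ and $v_j'$ lie in different nodes.

**Lemma 8.** *If $i\le j$ and $v_i$ is either $a$ or an exit, then $p(v_i)-p(v_j)\le c(Q[v_i,v_j])$.*

*Proof.* Sum (1) along the subpath with alternating signs. By (E1),

$$p(v_i)-p(v_j)\le c(Q[v_i,v_j])+2\sum_S y(S)(x_S-z_S),$$

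where $x_S$ and $z_S$ count the edges of the subpath in $X[S]$ and $Z[S]$. It suffices to show $x_S\le z_S$ whenever $y(S)>0$.

Otherwise some maximal run of consecutive edges of the subpath inside $S$ begins and ends with an edge of $X$. The subpath ends with an edge of $Z$, so the run is followed by an edge of $Z$ leaving $S$. By (E2), this is the only edge of $Z$ leaving $S$, and $a\notin S$. The run must therefore begin at $v_i$. But then $v_i\ne a$, and $v_i$ is not an exit because $v_i,v_i'\in S$. This contradicts the choice of $v_i$. $\square$

### 3.3 The Partitions

*Proof of Theorem 4.* For each of the $O(n)$ states of the search up to time $8\gamma$, put the following partitions in the list, omitting empty classes.

1. For each outer node $B$, the partition $\{B,V(H)\setminus B\}$.
2. For each set of at most $K/\gamma$ outer nodes and each threshold $\theta>0$, the partition in which every chosen node is a class and the other nodes form two classes: $W_0$, the union of those with $|P(N)|\ge\theta$, and $W_1$, the union of the rest.

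Within one state, the order of the values $|P(N)|$ is determined by the times at which the nodes were first reached. So the list has size $n^{O(K/\gamma)}$ and can be computed in that time.

Let $X$ be as in the theorem. The last sum in (2) is the integral over time of $\sum_{B\text{ outer}}(d(B)-1)$, and it is at most $K$. Hence there is a time $t\in[7\gamma,8\gamma]$ at which

$$\sum_{B\text{ outer}}\bigl(d(B)-1\bigr)\le K/\gamma.$$

Fix this time. An irregular node has $d(B)\ge3$. So there are at most $K/(2\gamma)$ irregular nodes, and at most $3K/(2\gamma)$ edges of $X$ leave them.

Suppose first that some outer node $B$ has $c(X[B])\ge\gamma$. Then $\{B,V(H)\setminus B\}$ satisfies (a), because $d(B)\le1+K/\gamma$. It satisfies (b) by Lemma 7 and the choice of $B$. We may therefore assume that

$$c(X[N])<\gamma\quad\text{for every node }N.\tag{4}$$

**Choosing the threshold.** For a regular node $N$ put

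$$\eta(N)=c(X[N])+s(X[N])+\sum_{S\subseteq N}y(S)\bigl(d(S)-1\bigr).$$

Let $e=uv\in X$ join two different regular nodes $N$ and $N'$. By (1) we have $p(u)+p(v)=c(e)-s(e)$. Together with (3), this gives

$$\bigl||P(N)|-|P(N')|\bigr|\le|P(N)+P(N')|\le c(e)+s(e)+\eta(N)+\eta(N').$$

Each regular node meets at most one such edge. By (2), the right-hand sides therefore add up to at most $2c(X)\le2K$. By averaging, there is a threshold

$$\theta\in[t-2\gamma,\ t-\gamma]$$

for which at most $2K/\gamma$ of these edges have exactly one end in a node with $|P|\ge\theta$. Note that $\theta\ge5\gamma$.

Let $\mathcal W$ be the partition of the second kind given by $\theta$ and the set of irregular nodes. At most $2K/\gamma+3K/(2\gamma)$ edges of $X$ join different classes, which proves (a). For the irregular nodes, (b) is Lemma 7. It remains to prove (b) for $W_1$ and $W_0$.

**The class $W_1$.** Let $t'=t-\theta\ge\gamma$. A vertex reached by time $t'$ lies, at time $t$, in a node with $|P|\ge\theta$. So all vertices of $W_1$ were unreached at time $t'$, and $s_{t'}(e)=c(e)$ for each $e\in X[W_1]$. Applying (2) at time $t'$ gives

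$$c(X\setminus X[W_1])\ge c(X)-s_{t'}(X)\ge t'\ge\gamma.$$

**The class $W_0$.** We find the required cost on the path $Q$. Let $u_0=a$, and let $u_1,\dots,u_q$ be the exits after $a$, in order. The last vertex $v_m'$ of $Q$ is unreached. Hence $u_q=v_m$, and

$$p(u_0)=t,\qquad p(u_q)\le c(v_mv_m')\le\gamma.$$

Consider a segment $Q[u_{l-1},u_l]$. Only its first edge can be an edge of $X$ between different nodes. The segment also uses at most one edge of $Z$ between different nodes, since at most one edge of $Z$ leaves any node. By (E3), we obtain:

> $(\ast)$ The edges of $X$ on $Q[u_{l-1},u_l]$ that lie inside nodes all lie in one outer node $N$. Either $u_l\in N$, or $u_l$ is an inner vertex matched to the base of $N$, in which case $|P(N)|=|p(u_l)|$.

By (4), each segment costs at most $2\gamma$. Lemma 8 then gives

$$p(u_l)\ge p(u_{l-1})-2\gamma.\tag{5}$$

Next consider an exit $u\in W_0$. If $u$ is inner, then $p(u)\le-\theta$. Otherwise $u$ lies in a regular outer node, and (3) and (4) give $p(u)>\theta-\gamma$. Thus no exit with potential in $(-\theta,\theta-\gamma]$ belongs to $W_0$.

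Let $i$ be the last index with $p(u_i)>\theta-\gamma$. It exists and is smaller than $q$. Let $j>i$ be the first index after $i$ with $p(u_j)\le\gamma$. By (5),

$$-\gamma<p(u_l)\le\theta-\gamma\qquad\text{for } i<l\le j.$$

So none of $u_{i+1},\dots,u_j$ belongs to $W_0$.

It follows that no edge of $X$ on $Q[u_{i+1},u_j]$ lies in $X[W_0]$. Indeed, an edge between different nodes starts at one of these exits. By $(\ast)$, any other edge lies in a node that either contains one of these exits or has $|P|<\theta$.

Since $c$ vanishes on $Z$, Lemma 8 and (5) yield

$$c(X\setminus X[W_0])\ge c(Q[u_{i+1},u_j])\ge p(u_{i+1})-p(u_j)\ge(\theta-3\gamma)-\gamma\ge\gamma.\qquad\square$$

## 4 A Multi-Criteria PTAS for $k$-BUDGETED PERFECT MATCHING

If $L_i=0$, delete all edges with $\ell_i(e)>0$ and reset $L_i$ to $1$. After scaling, we may assume that every budget equals $1$. Define the *mass* of an edge by $\mu(e)=\sum_i\ell_i(e)$. A feasible solution has mass at most $k$. Set

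$$\gamma=\frac{\varepsilon}{400k^2},\qquad\delta=\frac{\gamma^2}{8k}.$$

An edge is *heavy* if its mass exceeds $\delta$, and *light* otherwise.

A *subproblem* is a pair $(F,\mathcal P)$, where $F$ is a matching and $\mathcal P$ is a partition of the vertices not covered by $F$. Its *residual graph* $R$ consists of these vertices and the light edges that lie inside a part of $\mathcal P$.

The algorithm explores a forest of subproblems. There is one root for each matching $F$ of at most $k/\delta$ heavy edges, with all remaining vertices in one part. A subproblem is processed as follows.

1. Test whether the perfect matching polytope of $R$ contains a point that satisfies the budgets $1-\ell_i(F)$. If not, abandon the subproblem. Otherwise compute a matching $Z$ of $R$ by Lemma 5.
2. If $Z$ is perfect in $R$, output $F\cup Z$ and halt.
3. Choose a part $A\in\mathcal P$ containing an exposed vertex. On $R[A]$, let $c=0$ on $Z[A]$ and $c=\mu$ elsewhere. Compute a minimum-cost matching of $R[A]$ with $|Z[A]|+1$ edges. If it costs at most $25\gamma$, substitute it for $Z[A]$ and return to Step 2.
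4. Otherwise apply Theorem 4 to $R[A]$, $Z[A]$ and $c$, with $K=k$. Create a child for each partition $\mathcal W$ in the list and each matching $F'$ of at most $4k/\gamma$ edges of $R[A]$. The child has the matching $F\cup F'$, and the part $A$ is replaced by the nonempty sets $W\setminus V(F')$ with $W\in\mathcal W$.

The matching in Step 3 exists, because $R$ has a perfect matching by Step 1. Subproblems at depth greater than $4k/\gamma$ are discarded. If nothing is output, the algorithm reports infeasibility.

*Proof of Theorem 1.* **Quality of the output.** After Step 1, the matching $F\cup Z$ satisfies all budgets. There are at most $16k^2$ substitutions in Step 3, and each adds new edges of total mass at most $25\gamma$. Removing edges does not increase any length. Hence an output $M$ is a perfect matching with

$$\ell_i(M)\le1+16k^2\cdot25\gamma=1+\varepsilon\qquad\text{for all } i.$$

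**Existence of an output.** Let $X$ be a perfect matching that satisfies all budgets. Call a subproblem *consistent* if $F\subseteq X$ and $X\setminus F$ is a perfect matching of its residual graph. The root given by the heavy edges of $X$ is consistent. A consistent subproblem is not abandoned in Step 1. Define its potential as

$$\Psi(F,\mathcal P)=\sum_{A\in\mathcal P}\min\Bigl\{1,\frac{4\mu(X[A])}{\gamma}\Bigr\}.$$

We have $0\le\Psi\le4k/\gamma$. We show that a consistent subproblem that reaches Step 4 has a consistent child whose potential is larger by at least $1$.

The set $X[A]$ is a perfect matching of $R[A]$. It costs at most $k$, and each of its edges costs at most $\delta\le\gamma$. Let $\mathcal W$ be the partition that Theorem 4 provides for it, and let $F'$ be the set of its edges that join different classes. By (a), the pair $\mathcal W,F'$ defines a child, and this child is consistent. Moreover,

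$$\mu(F')\le\frac{4k}{\gamma}\,\delta=\frac\gamma2.$$

Put $m_W=\mu(X[W])=\mu(X[W\setminus V(F')])$. Since $c\le\mu$, property (b) implies

$$\sum_{W'\ne W}m_{W'}\ge\gamma-\mu(F')\ge\frac\gamma2\qquad\text{for every }W\in\mathcal W.\tag{6}$$

If some $m_W$ is at least $\gamma/4$, that part contributes $1$ to the new potential, and by (6) the other new parts together contribute at least $1$. If every $m_W$ is smaller than $\gamma/4$, the new parts contribute $\sum_W4m_W/\gamma\ge2$. The old part $A$ contributed at most $1$, and all other parts are unchanged. So the potential grows by at least $1$.

A consistent subproblem at depth $j$ along this branch thus has $\Psi\ge j$. The branch therefore never exceeds depth $4k/\gamma$, and it must end in Step 2 with an output.

**Running time.** There are $n^{O(k/\delta)}$ roots. Each subproblem is processed in time $n^{O(k/\gamma)}$ and has $n^{O(k/\gamma)}$ children. The depth is at most $4k/\gamma$. The total is $n^{O(k^2/\gamma^2)}=n^{O(k^6/\varepsilon^2)}$. $\square$

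## 5 Conclusions

At any fixed accuracy, multi-objective minimization over perfect matchings needs neither randomness nor an algorithm for EXACT MATCHING. The same holds for $f$-factors, and hence for cycle covers: apply Tutte's reduction to perfect matching [17] and give the auxiliary edges length zero.

Our result does not settle the question from [13] of a PTAS for 1-BUDGETED PERFECT MATCHING in general graphs that respects the budget exactly. Nor does it settle the FPTAS questions posed there. For maximization we obtain only the additive guarantee of Corollary 3. A relative guarantee would have to charge for removed edges, and then an expensive augmentation need not reveal anything about the unknown solution.

It is also natural to ask for an analogue of Theorem 1 for common bases of two arbitrary matroids. Shortest augmenting paths still provide thin cuts there. However, fixing a constant number of elements need not make the two sides independent.

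## Appendix

*Proof of Corollary 2.* Assume $\varepsilon\le1$. For a perfect matching $X$, the value $\ell_i(X)$ lies between $\ell_i(e)$ and $n\ell_i(e)$, where $e$ is an $\ell_i$-longest edge of $X$. As candidates for $L_i$, take all numbers $\ell_i(e)(1+\varepsilon/3)^j$ with $e\in E$, $j\ge0$ and $(1+\varepsilon/3)^j\le2n$. One candidate lies between $\ell_i(X)$ and $(1+\varepsilon/3)\ell_i(X)$.

Apply Theorem 1 with accuracy $\varepsilon/3$ to each of the polynomially many tuples of candidates, and collect the outputs. The first statement follows from $(1+\varepsilon/3)^2\le1+\varepsilon$.

For the min-max problem, return the best collected matching. For the budgeted problem, include $w$ among the lengths, and return the lightest collected matching whose $i$th length is at most $(1+\varepsilon)L_i$ for every $i$. $\square$

*Proof of Corollary 3.* Write $\nu_i=\nu(w_i)$. We may assume $I_i=[a_i,b_i]\subseteq[-\nu_i,\nu_i]$. Build a matching greedily in order of decreasing $|w_i|$. Let $\pi_i(v)$ be the value of $|w_i|$ on the greedy edge covering $v$, or zero if there is none. Then $\pi_i(u)+\pi_i(v)\ge|w_i(uv)|$ for every edge $uv$, and $\pi_i(V)\le2\nu_i$.

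The lengths

$$\ell_i^{\pm}(uv)=\pi_i(u)+\pi_i(v)\pm w_i(uv)$$

are nonnegative, and every perfect matching $M$ has $\ell_i^\pm(M)=\pi_i(V)\pm w_i(M)$. So $w_i(M)\in I_i$ is equivalent to the two budget constraints

$$\ell_i^+(M)\le\pi_i(V)+b_i,\qquad \ell_i^-(M)\le\pi_i(V)-a_i.$$

If one of these budgets is negative, the instance is infeasible. Otherwise both lie in $[0,3\nu_i]$, and Theorem 1 with $2k$ budgets and accuracy $\varepsilon/3$ gives the claim. For EXACT MATCHING, let $w_1$ be the indicator function of the red edges and take $I_1=\{r\}$. $\square$
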